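\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{assumption}[equation]{Standing Assumption}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\Lin}{\mathcal L}
\newcommand{\D}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\begin{abstract}
We prove that a closed orientable Riemannian $3$-manifold is a graph manifold as soon as each of its points is the center of a ball whose volume ratio is below $\frac{4\pi}{3}(1-Cr^2/\rho^2)$. Here $r$ is the radius, $\rho$ is the scale of a local lower bound on scalar curvature, and $C$ is universal. Thus the local collapsing theorem needs neither collapsing nor a sectional curvature bound. The constant $\frac{4\pi}{3}$ and the exponent $2$ are optimal.
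\end{abstract}

\title{Local Volume Deficits in 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
The local collapsing theorem recognizes a graph manifold from the volumes of its balls. It was stated by Perelman \cite[Theorem 7.4]{P2}, and we start from the version proved by Kleiner and Lott \cite{KL2}. It has two geometric hypotheses: a local lower bound on sectional curvature, and a volume ratio below a small unspecified constant. In this paper we replace sectional curvature by scalar curvature, and the small constant by any number below the Euclidean ratio. We also find the exact order of the volume deficit that is needed.

Below we state the results, outline the proof and discuss earlier work.

\subsection{Statement of results}
Put $c_3=\frac{4\pi}{3}$ and let $R$ denote scalar curvature. Graph manifolds are as in \cite[Definition 1.2]{KL2}; the class is closed under connected sums.

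\begin{definition}
The \emph{scalar curvature scale} at a point $p$ is
\[
\rho_p=\sup\{r>0 : R\ge -r^{-2}\text{ on }B(p,r)\}\in(0,\infty].
\]
Replacing $R$ by the sectional curvatures gives the curvature scale of \cite{KL2}, which we write as $\rho^{\sec}_p$.
\end{definition}

The following is \cite[Theorem 18.1]{KL2}. It is the main theorem of that paper with the bounds on derivatives of curvature removed.

\begin{theorem}[Kleiner--Lott]\label{KL}
There is a $w_0>0$ such that a closed orientable Riemannian $3$-manifold is a graph manifold if, at each point $p$, either $\rho_p^{\sec}=\infty$ or $\vol B(p,\rho^{\sec}_p)<w_0(\rho^{\sec}_p)^3$.
\end{theorem}

Our main result is the following.

\begin{theorem}\label{main}
There is a constant $C_*<\infty$ with the following property. Let $M$ be a closed connected orientable Riemannian $3$-manifold. Suppose that for each $p\in M$ there is some $r>0$ with
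\begin{equation}\label{deficit}
\vol B(p,r)<c_3r^3\left(1-C_*\frac{r^2}{\rho_p^2}\right).
\end{equation}
Then $M$ is a graph manifold.
\end{theorem}

The radius may depend arbitrarily on $p$. Equivalently, if $M$ is not a graph manifold then there is a single point at which \eqref{deficit} fails for all radii.

\begin{corollary}\label{cor}
Given any $w\in(0,c_3)$, put $\kappa=C_*^{-1/2}(1-w/c_3)^{1/2}$. If each $p\in M$ has a radius $r\le\kappa\rho_p$ with $\vol B(p,r)<wr^3$, then $M$ is a graph manifold.
\end{corollary}

Since $\rho_p\ge\rho_p^{\sec}/\sqrt6$, the corollary for any one value of $w$ contains Theorem \ref{KL}: take $r=\kappa\rho_p^{\sec}/\sqrt6$ and $w_0$ small. The next result shows that the error term in \eqref{deficit} cannot be dropped or replaced by $o(r^2/\rho_p^2)$. In particular, Corollary \ref{cor} fails at $w=c_3$ for every $\kappa>0$.

\begin{theorem}\label{sharp}
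There are a closed orientable $3$-manifold $M$, not a graph manifold, and a constant $c>0$ with the following property. For each $\eps>0$ there is a metric on $M$ in which every point $p$ has a radius $r\le\eps\rho_p$ with
$\vol B(p,r)\le c_3r^3(1-cr^2/\rho_p^2)$.
\end{theorem}

Our constant $C_*$ is not effective, and we do not treat manifolds with boundary. Theorem \ref{KL} is an input to the argument, so we do not obtain a new proof of it.

\subsection{Outline of the proof}
Suppose that $M$ is not a graph manifold. We make a conformal change so that the scalar curvature scale becomes comparable to one, and run the singular Ricci flow. The logarithm of the conformal factor is evolved by the heat equation. This gives a positive supersolution $Q$ of the heat equation, which takes the place of the scalar curvature (Section \ref{sec-standing}). A noncollapsed point where $tQ$ is small has a large, almost flat backward neighborhood (Section \ref{sec-flat}).

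Theorem \ref{KL} provides a noncollapsed point near time one. The main task is to carry this information \emph{backward} to time zero. There are four steps.
\begin{enumerate}
\item A maximum principle, applied to the Nash entropy minus $Q$, gives a point at an early time where $Q$ is bounded and the heat kernel distinguishes all three directions. Such a point is noncollapsed (Section \ref{sec-entropy}).
\item From there we minimize an action, leaving the endpoint at time zero free. The endpoint is $p$. The flow is almost Euclidean near $p$ at every small scale, and $Q$ is bounded along its worldline (Section \ref{sec-select}).
\item The ball of radius $r$ around $p$ stays smooth down to a time comparable to $r^6$. Its volume at that time is at least $c_3r^3-O(r^5)$, because the Bianchi identity reduces the first order term to scalar curvature (Section \ref{sec-ball}).
\item The heat flow of the distance from $p$ transfers this bound to time zero, at the cost of changing the radius by $O(r^3)$ (Section \ref{sec-proof}).
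\end{enumerate}

\subsection{Earlier work}
Other proofs of the collapsing theorem appear in \cite{SY,BBBMP,MT,CG}. They all assume a lower sectional curvature bound and a small volume ratio. Under a global lower Ricci bound, Gromov \cite{Gr} showed that the simplicial volume vanishes when all unit balls have small volume. Guth \cite{Gu} and Sabourau \cite{Sa} find large balls in the universal cover of a hyperbolic manifold carrying an arbitrary metric, under smallness assumptions on volume. Theorem \ref{main} concerns balls in $M$ itself.

Several of our tools are borrowed. The function $Q$ is a variant of Perelman's weighted scalar curvature \cite{P1}. The pointed Nash entropy was studied by Hein and Naber \cite{HN}, and its subsolution property is due to Bamler \cite{Bam}. Heat kernels on singular flows were developed by Lai \cite{Lai} and Li \cite{Li}; we prove the few facts that we need. A related link between heat flow and almost Euclidean volume, on a fixed manifold, appears in \cite[Section 3]{KZ}. The action in step (2) is Lott's version \cite{Lo} of Perelman's $\mathcal L$-length, with boundary terms added. The expression of the first variation of the volume of a ball through scalar curvature also appears in \cite{WW}. As far as we know, what is new is the backward argument (1)--(4) and the example in Theorem \ref{sharp}.

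\section{Notation and conventions}

The letters $C$ and $c$ denote positive universal constants, which may change from line to line. Any dependence on $M$ is mentioned explicitly. We write $\Box=\D_t-\Delta$ and call $v$ a subsolution if $\Box v\le0$.

In a Ricci flow spacetime, $(x,t)$ is a point of the time-$t$ slice, and $(x,s)$ is the point at time $s$ on the same worldline. The parabolic neighborhood $P(x,t,r,-\tau)$ consists of the points, at times in $[t-\tau,t]$, on worldlines through the ball $B(x,t,r)$. It is \emph{unscathed} if the ball is relatively compact and these worldlines exist on all of $[t-\tau,t]$.

We use freely the Bishop--Gromov inequality, the injectivity radius estimate of \cite{CGT}, Shi's estimates, and the local form of Hamilton's compactness theorem \cite[Appendix E]{KL1}.

\section{Preliminaries}

\subsection{Singular Ricci flows}
Let $(M,g(0))$ be a closed connected orientable $3$-manifold. By \cite[Theorem 1.3]{KL3}, there are Ricci flows with surgery $\M^j$ starting from $M$, with surgery parameters tending to zero, that converge to a \emph{singular Ricci flow} $\M$. This is a smooth Ricci flow spacetime whose slices $\M_t$ may be noncompact. Convergence means that there are time-preserving diffeomorphisms between open subsets of $\M^j$ and $\M$, under which the metrics and time vector fields converge smoothly on compact sets. For large $j$, both open subsets contain any given sublevel set of $R$.

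The cited theorem assumes that the initial metric is normalized. We achieve this by a rescaling, which we then undo. We consider only times $t\in[0,1]$. The flow has the following properties; see \cite[Theorem 1.3 and Appendix A]{KL3} and \cite[Theorem 1.4]{KL4}.
\begin{enumerate}
\item[(S1)] The function $R$ is proper and bounded below on $\M$. On an initial time interval, $\M$ is the ordinary Ricci flow.
\item[(S2)] At points where $R$ is large enough, depending on $M$, we have $|\nabla R|\le CR^{3/2}$ and $|\D_tR|\le CR^2$. At such points $P(x,t,cR^{-1/2},-cR^{-1})$ is unscathed, with $|\Rm|\le CR(x,t)$.
\item[(S3)] (Hamilton--Ivey) If a sectional curvature at $(x,t)$ equals $-X$ with $tX\ge C$, then $R(x,t)\ge cX\log(tX)$.
\item[(S4)] The slice $\M_t$ is compact for almost every $t$.
\end{enumerate}

The next proposition combines two estimates of Perelman. Its constants do not depend on the initial metric.

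\begin{proposition}\label{perelman}
Given $w>0$ and $A\ge1$, there are $\bar r,\tau>0$ and $C'<\infty$ with the following property. Suppose that $r\le\bar r\sqrt t$, and that $B(x,t,r)$ is relatively compact, with sectional curvatures at least $-r^{-2}$ and volume at least $wr^3$. Then $P(x,t,Ar,-\tau r^2)$ is unscathed, and $|\Rm|\le C'r^{-2}$ on it.
\end{proposition}

\begin{proof}
For flows with surgery, the following are \cite[Corollary 6.8 and Proposition 6.3(c)]{P2}; see also \cite[Sections 81--86]{KL1}. They hold when the surgery parameter is small enough in terms of $r,t,w,A$, hence in $\M^j$ for large $j$.

(a) Under the stated hypotheses, with $\bar r=\bar r(w)$, the set $P(x,t,r/4,-\tau(w)r^2)$ is unscathed and $R\le C(w)r^{-2}$ on it.

(b) If $P(x,t,r,-r^2)$ is unscathed with $|\Rm|\le r^{-2}$, $\vol B(x,t,r)\ge A^{-1}r^3$ and $r\le\bar r(A)\sqrt t$, then $R\le C(A)r^{-2}$ on $B(x,t,Ar)$.

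By (a) and pinching, (b) applies at a scale $c(w)r$. It bounds $r^2|\Rm|$ on $B(x,t,3Ar)$. By volume comparison, (a) then applies at a scale $c(w,A)r$ around each point of $B(x,t,Ar)$. The resulting bounds confine the parabolic neighborhood to a fixed sublevel set of $R$, so they pass to $\M$.
\end{proof}

\subsection{The heat equation}
If $\Box u=0$ on an unscathed set $P=P(x,t,r,-r^2)$ with $|\Rm|\le r^{-2}$, then on the neighborhood of half the size we have the usual estimates
\begin{equation}\label{local}
r|\nabla u|\le C\sup_P|u|,\qquad r|\nabla^2u|\le C\sup_P|\nabla u|.
\end{equation}
Fix a constant $k_0$, depending on $M$, with $R+k_0\ge1$ on $\M$.

\begin{lemma}\label{maxp}
Let $v$ be continuous on $\M_{[s,1]}$ and a subsolution where it is positive. If $v\le0$ at time $s$, and $\max(v,0)=o(R)$ as $R\to\infty$, then $v\le0$.
\end{lemma}

\begin{proof}
Otherwise, by (S1), $v-\eps e^t(R+k_0)$ attains a positive maximum for small $\eps>0$. This is impossible since $\Box(e^t(R+k_0))>0$.
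\end{proof}

\begin{lemma}\label{heat}
Each $u_0\in C(M)$ extends uniquely to a bounded solution $u$ of $\Box u=0$ on $\M$. It has the form $u(x,t)=\int_MK(x,t;y)u_0(y)\,dV_0(y)$, where $K$ is smooth and $\int K\,dV_0=1$. For each $s>0$, the kernel $K$ lies between positive constants on $\{t\ge s\}$. Moreover:
\begin{enumerate}
\item If $u_0$ is $\ell$-Lipschitz then $|\nabla u|$ is a subsolution and $|\nabla u|\le\ell$.
\item $2t|\nabla u|^2\le\int Ku_0^2\,dV_0$.
\item If $0\le u_0\le1$ then $t|\nabla u|^2\le u^2\log(1/u)$.
\end{enumerate}
Parts (2) and (3) also hold for bounded measurable $u_0$.
\end{lemma}

\begin{proof}
Solve the equation on $\M^j$. At each surgery time, extend the solution continuously over the caps, keeping its upper and lower bounds. By interior estimates a subsequence converges on $\M$. Uniqueness follows from Lemma \ref{maxp}. The kernel is obtained by continuing, in the same way, the heat kernel of the initial smooth flow.

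By approximation we may take $u_0$ smooth, and positive in (3). By (S2) and \eqref{local}, $|\nabla u|=O(R^{1/2})$ as $R\to\infty$. Since $\Box|\nabla u|^2=-2|\nabla^2u|^2$, part (1) follows from Kato's inequality and Lemma \ref{maxp}. The functions $2t|\nabla u|^2+u^2$ and $t|\nabla u|^2/u+u\log u$ are therefore bounded, and they are subsolutions (cf. \cite{Zh}). Lemma \ref{maxp} gives (2) and (3).
\end{proof}

\section{Standing assumptions}\label{sec-standing}

We first reduce Theorem \ref{main} to a statement with a smooth scale function.

\begin{assumption}\label{standing}
The manifold $(M,g_M)$ is closed, connected, orientable and $3$-dimensional, and is not a graph manifold. The function $\sigma$ is smooth and positive on $M$, with $|\nabla\sigma|\le1$ and $R_{g_M}\ge-\sigma^{-2}$.
\end{assumption}

\begin{proposition}\label{reduced}
Under Standing Assumption \ref{standing}, there is a point $p\in M$ such that
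$\vol B(p,r)\ge c_3r^3(1-Cr^2/\sigma(p)^2)$ for all $r>0$.
\end{proposition}

This implies Theorem \ref{main}, as follows. Suppose that $M$ is not a graph manifold. If $R\ge0$, then Proposition \ref{reduced} with a large constant $\sigma$ contradicts the finiteness of $\vol(M)$. So $\rho$ is finite. It is positive and $1$-Lipschitz, and $R(p)\ge-\rho_p^{-2}$. Smoothing $\frac34\rho$ gives an admissible $\sigma$ with $\frac12\rho\le\sigma\le\rho$, and we take $C_*=4C$.

Standing Assumption \ref{standing} is in force through Section \ref{sec-proof}. Let $\M$ be the singular flow starting from $g(0)=\sigma^{-2}g_M$. Let $\phi$ be the bounded solution of $\Box\phi=0$ with initial value $\log\sigma$. Put
\[
\hat g=e^{2\phi}g,\qquad Q=R-4\Delta\phi-9|\nabla\phi|^2+9.
\]
Thus $\hat g(0)=g_M$. Unless indicated otherwise, geometric quantities refer to $g$. The scalar curvature of $\hat g$ is $e^{-2\phi}(R-4\Delta\phi-2|\nabla\phi|^2)$.

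\begin{lemma}\label{Q}
We have $|\nabla\phi|\le1$ and $Q\ge1$, and $Q$ is proper. Also
\begin{equation}\label{Qevol}
|\Ric|^2+2|\nabla^2\phi|^2\le\Box Q\le C(|\Ric|^2+|\nabla^2\phi|^2),
\end{equation}
and $Q-9\le R-4\Delta\phi\le Q$.
\end{lemma}

\begin{proof}
At time zero, $|\nabla\phi|\le1$ and $R-4\Delta\phi-2|\nabla\phi|^2\ge-1$, so $Q\ge1$ there. The gradient bound persists by Lemma \ref{heat}. Since $\Box\Delta\phi=2\langle\Ric,\nabla^2\phi\rangle$, we have
\[
\Box Q=2|\Ric|^2-8\langle\Ric,\nabla^2\phi\rangle+18|\nabla^2\phi|^2,
\]
which gives \eqref{Qevol}. By (S2) and \eqref{local}, $\Delta\phi=O(R^{1/2})$ as $R\to\infty$. Hence $Q$ is proper, and Lemma \ref{maxp} gives $Q\ge1$.
\end{proof}

\begin{lemma}\label{L1}
If $v\ge0$ is a bounded, locally Lipschitz subsolution on $\M_{[s,t]}$, then
$\int_{\M_t}ve^{2\phi}\,dV\le e^{13(t-s)}\int_{\M_s}ve^{2\phi}\,dV$.
\end{lemma}

\begin{proof}
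The function $v_\eps=\max(v-\eps(R+k_0),0)$ is a subsolution with compact support. Integration by parts gives
\[
\frac{d}{dt}\int v_\eps e^{2\phi}\,dV\le\int v_\eps(4\Delta\phi+4|\nabla\phi|^2-R)e^{2\phi}\,dV\le13\int v_\eps e^{2\phi}\,dV.
\]
Now let $\eps\to0$.
\end{proof}

\section{Propagation of flatness}\label{sec-flat}

In this section we show that smallness of $Q$ at one noncollapsed point makes a large backward neighborhood almost flat.

\begin{definition}
A point $(x,t)$ is \emph{$r$-regular} if $r^2<t$, $\inj(x,t)\ge r$, and $P(x,t,r,-r^2)$ is unscathed with $|\Rm|\le r^{-2}$.
\end{definition}

\begin{lemma}\label{flatlimit}
Let $(x_j,t_j)$ be $r_j$-regular points in a sequence of flows as in Section \ref{sec-standing}, with $r_j^2Q(x_j,t_j)\to0$. Rescale so that $r_j=1$. Then for all $D<\infty$ and $S<\liminf t_j$, the set $P(x_j,t_j,D,-S)$ is unscathed for large $j$, and $|\Rm|\to0$ uniformly on it.
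\end{lemma}

\begin{proof}
We rescale $Q$ like a curvature. Since $Q\ge1$ before rescaling, $r_j\to0$. So $|\nabla\phi|\to0$ after rescaling. We will use the following observation.

$(*)$ \emph{If backward parabolic neighborhoods of $(x_j,t_j)$ of a fixed size are unscathed, with uniformly bounded curvature, then $|\Rm|$ and $Q$ tend to zero on all smaller ones.}

Indeed, $\Delta\phi\to0$ by \eqref{local}, so $Q-R\to0$. Any limit flow has $R\ge0$, with equality at its basepoint. By the strong maximum principle it is Ricci-flat, hence flat.

\emph{Step 1: the time $t_j$.} Let $D$ be the supremum of the radii of balls around $(x_j,t_j)$ that are relatively compact for large $j$ and on which $|\Rm|\to0$. By $(*)$, $D\ge1$. Suppose that $D<\infty$. Any subsequential limit of the $D$-balls is a flat ball with center $x$, and $\inj(x)\ge1$. The map $\exp_x$ is a local isometry from $B=B(0,D)\subset\R^3$ onto it.

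We claim that $\exp_x$ has multiplicity at most $m=m(D)$. If $v_1,\dots,v_n$ have the same image, let $\gamma_i$ be the Euclidean isometry with $\gamma_iv_1=v_i$ and $\exp_x\circ\gamma_i=\exp_x$ near $v_1$. For $\gamma=\gamma_k\gamma_i^{-1}$, the identity $\exp_x\circ\gamma=\exp_x$ holds on the convex set $B\cap\gamma^{-1}B$. The $\gamma_i$ lie in a compact set depending only on $D$. So if $n$ is large, there are $i\ne k$ with $|\gamma(0)|<1$. Since $\inj(x)\ge1$, this forces $\gamma(0)=0$ and then $\gamma=\mathrm{Id}$, a contradiction.

Put $w=c_3/(2m)$ and $a=\min(\frac14,\bar r(w,4))$. By the claim, for large $j$ every ball of radius $a$ centered within distance $D-2a$ of $x_j$ has volume at least $wa^3$. Proposition \ref{perelman} bounds the curvature on $P(x_j,t_j,D+2a,-\tau a^2)$. By $(*)$, $|\Rm|\to0$ on $B(x_j,t_j,D+a)$. This contradicts the definition of $D$, so $D=\infty$.

\emph{Step 2: earlier times.} Choose $a\in(0,\frac14)$ with $a\le\bar r(c_3/2,4)\sqrt{t_j-S}$ for large $j$. Suppose that, at times $t_j'\in[t_j-S,t_j]$, the balls $B(x_j,t_j',a)$ converge to a Euclidean ball and $Q(x_j,t_j')\to0$. This holds for $t_j'=t_j$. By Proposition \ref{perelman} and $(*)$, the functions $|\Rm|$ and $Q$ tend to zero on $P(x_j,t_j',3a,-\frac34\tau a^2)$. So the same supposition holds at all times in $[t_j'-\frac12\tau a^2,t_j']$.

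After finitely many steps, we find that $(x_j,t)$ is regular at a fixed scale, with $Q\to0$, uniformly for $t\in[t_j-S,t_j]$. Step 1 applies at any sequence of such times. Thus, for each $D$, $|\Rm|\to0$ uniformly on the balls $B(x_j,t,2D)$. The worldlines through $B(x_j,t_j,D)$ remain in these balls, and they exist on $[t_j-S,t_j]$ by (S1).
\end{proof}

For the quantitative version, define a function on $\M$ by
\begin{equation}\label{q}
q=Q+t\,(|\Rm|^2+|\nabla^2\phi|^2)+t^2(|\nabla\Rm|^2+|\nabla^3\phi|^2).
\end{equation}

\begin{lemma}\label{flat}
Given $\iota\in(0,1)$ and $A\ge2$, there are $\eps(\iota,A)>0$ and $C(\iota,A)<\infty$ with the following property. Suppose that $(x,t)$ is $\iota\sqrt t$-regular and $tQ(x,t)\le\eps(\iota,A)$. Then $P=P(x,t,A\sqrt t,-(1-A^{-1})t)$ is unscathed, and each $(y,s)\in P$ satisfies:
\begin{enumerate}
\item $t|\Rm|\le10^{-3}$.
\item If $d_t(x,y)\le D\sqrt t$ then $\inj(y,s)\ge c(\iota,D)\sqrt t$, where $c(\iota,D)$ does not depend on $A$. If $D\le\iota/100$, we can take $c(\iota,D)=0.9\,\iota$.
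\item If $s\le(1-A^{-1})t$ then $q(y,s)\le C(\iota,A)\,Q(x,t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale so that $t=1$. By Lemma \ref{flatlimit}, as $\eps\to0$ the flows subconverge smoothly, on times in $(0,1]$, to static complete flat flows. This gives (1) and (2). It also gives uniformly bounded geometry on the neighborhood with $2A$ in place of $A$.

For (3), compare $Q\ge0$ with its Duhamel representation by the Dirichlet heat kernel of that neighborhood. The kernel based at $(x,1)$ has a uniform positive lower bound on an intermediate region $P'$, whose times are at most $1-\frac1{2A}$. Hence
\[
\iint_{P'}(Q+\Box Q)\le C(\iota,A)\,Q(x,1).
\]
By \eqref{Qevol}, and since $|\Rm|\le C|\Ric|$ in dimension three, this bounds the $L^2$-norms of $\Rm$ and $\nabla^2\phi$ on $P'$. Both tensors satisfy equations $\Box U=\Rm*U$, which we regard as linear equations with controlled coefficients. Interior estimates bound their squares, and the squares of their first derivatives, by $C(\iota,A)Q(x,1)$. In particular $\Box Q$ has such a bound. The local maximum principle then bounds $Q$ by its $L^1$-norm and the supremum of $\Box Q$.
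\end{proof}

\section{A noncollapsed point at an early time}\label{sec-entropy}

In this section we find a point to which Lemma \ref{flat} applies.

\begin{proposition}\label{early}
There are universal constants $\iota$ and $C_0$ with the following property. For every $t_1$ below a universal threshold, there is an $\iota\sqrt{t_0}$-regular point $(x_0,t_0)$ with $t_0\in[t_1/C_0,t_1]$ and $Q(x_0,t_0)\le C_0$.
\end{proposition}

We begin near time one. The next lemma is the only place where the topology of $M$ is used.

\begin{lemma}\label{thick}
There is a $c$-regular point $(z,t')$ with $t'\in[\frac12,1]$.
\end{lemma}

\begin{proof}
By (S4), we can choose $t'$ so that $\M_{t'}$ is compact and $t'$ is not a surgery time of any $\M^j$. For large $j$, the slice $\M_{t'}$ is diffeomorphic to a union of components of $\M^j_{t'}$. The other components have large scalar curvature everywhere. They are covered by canonical neighborhoods, so they are graph manifolds. The manifold $M$ is a connected sum of the components of $\M^j_{t'}$ with spherical space forms and copies of $S^1\times S^2$ \cite[Lemma 73.4]{KL1}. Hence some component of $\M_{t'}$ is not a graph manifold.

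By Theorem \ref{KL}, it contains a point $z$ with $\varrho=\rho_z^{\sec}<\infty$ and $\vol B(z,t',\varrho)\ge w_0\varrho^3$. If $\varrho$ is small, Proposition \ref{perelman} gives $|\Rm|\le C\varrho^{-2}$ on $B(z,t',2\varrho)$. Some sectional curvature in this ball equals $-\varrho^{-2}$, so (S3) gives $\varrho\ge c$. Now apply volume comparison and Proposition \ref{perelman} at a small universal scale.
\end{proof}

Define the Nash entropy $N$, and a quadratic form $I$ on the spatial tangent spaces, by
\[
N(x,t)=-\int K\log K\,dV_0-\frac32\log(4\pi et),\qquad I(v)=\int\frac{(\D_vK)^2}{K}\,dV_0.
\]
Here $K=K(x,t;\cdot)$, and $\D_v$ acts on $x$. Applying Lemma \ref{heat}(2) to $u_0=\D_vK/K$ gives $I(v)\le\frac1{2t}$ for unit vectors $v$. Therefore
\begin{equation}\label{boxN}
\Box N=\tr I-\frac3{2t}\le0.
\end{equation}
On the initial smooth interval $N\le0$, by Perelman's monotonicity formula \cite[Section 5]{Bam}. Since $N$ is bounded for $t\ge s>0$, Lemma \ref{maxp} gives $N\le0$ everywhere.

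\begin{lemma}\label{fisher}
For each $t_1\le\frac12$ there is a point $(x,t)$, with $t\in[ct_1,t_1]$, at which $Q\le C$ and $I(v)\ge\frac1{4t}$ for all unit vectors $v$.
\end{lemma}

\begin{proof}
Let $(z,t')$ be as in Lemma \ref{thick}. By \eqref{local}, $Q(z,t')\le C$, and $\phi$ has bounded oscillation on a parabolic neighborhood of $(z,t')$ of definite size. Lemma \ref{L1} gives $\int_{\M_t}K(\cdot\,;y)e^{2\phi}\,dV\le Ce^{2\phi(y,0)}$. The mean value inequality near $(z,t')$ then gives
\[
K(z,t';y)\le Ce^{2\phi(y,0)-2\phi(z,t')}.
\]
Take logarithms and integrate against $K(z,t';y)\,dV_0(y)$. The terms in $\phi$ cancel because $\Box\phi=0$. Hence $(N-Q)(z,t')\ge-C'$ for a universal $C'$.

As $N-Q$ is a subsolution, it is at least $-C'$ somewhere in $\M_{t_1}$. Put $t_2=e^{-4C'}t_1$. Since $Q$ is proper, the function $N-Q+\frac14\log(t/t_1)$ attains its maximum on $\M_{[t_2,t_1]}$ at some point $(x,t)$. The maximum is at least $-C'$, while the function is at most $-1-C'$ at time $t_2$. So $t>t_2$ and $Q(x,t)\le C'$.

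At the maximum, $\Box$ of this function is nonnegative. By \eqref{boxN} and \eqref{Qevol}, $\tr I\ge\frac5{4t}$ there. Each of the three eigenvalues of $I$ is at most $\frac1{2t}$, so each is at least $\frac1{4t}$.
\end{proof}

\begin{lemma}\label{inj}
Let $(x,t)$ be as in Lemma \ref{fisher}. If $r\le\frac12\sqrt t$ and $P(x,t,r,-r^2)$ is unscathed with $|\Rm|\le r^{-2}$, then $\inj(x,t)\ge cr$.
\end{lemma}

\begin{proof}
We may assume that $\inj(x,t)<r/10$. Then there is a geodesic loop at $x$ of length $\ell=2\inj(x,t)$. Let $v$ be its initial unit vector. Consider the probability measure $d\nu=K(x,t;\cdot)\,dV_0$ and the function $\xi=\sqrt t\,\D_vK/K$ on $M$. We have $\int\xi^2\,d\nu\ge\frac14$.

Apply Lemma \ref{heat}(3) to the indicator function of $E=\{\pm\xi>\lambda\}$, where $\lambda>0$. This gives $\lambda\nu(E)\le\nu(E)\sqrt{\log(1/\nu(E))}$, so $\nu(E)\le e^{-\lambda^2}$. Thus $\int\xi^4\,d\nu\le C$, and H\"older's inequality gives $\int|\xi|\,d\nu\ge c$.

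Let $u$ be the heat flow of $\operatorname{sign}\xi$. Then $\D_vu(x,t)\ge c/\sqrt t$. By Lemma \ref{heat}(2) and \eqref{local}, $|\nabla^2u|\le C/(r\sqrt t)$ along the loop. Since $u$ returns to its initial value,
\[
0\ge\frac{c\ell}{\sqrt t}-\frac{C\ell^2}{r\sqrt t}.
\]
Hence $\ell\ge cr$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{early}]
Take the point of Lemma \ref{fisher}. Let $r>0$ be the supremum of the radii allowed in Lemma \ref{inj}. The point is $cr$-regular, and $r^2Q\le Ct_1$. If $t_1$ is small, Lemma \ref{flatlimit} shows that $P(x,t,2r,-3r^2)$ is unscathed with $|\Rm|\le(2r)^{-2}$. By maximality, $r=\frac12\sqrt t$.
\end{proof}

\section{Selection of the center}\label{sec-select}

In this section we choose the point $p$. Let $(x_0,t_0)$ be as in Proposition \ref{early}; the parameter $t_1$ will be fixed below. For a time-preserving curve $\gamma$, we write $\dot\gamma$ for its spatial velocity.

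\begin{lemma}\label{curve}
There is a time-preserving curve $\gamma:[0,t_0]\to\M$, with $\gamma(t_0)\in B(x_0,t_0,\iota\sqrt{t_0})$, such that
\begin{equation}\label{action}
\int_0^t(Q+|\dot\gamma|^2)\,ds\le C_1\frac t{t_0}\qquad\text{for all }t\le t_0.
\end{equation}
The constant $C_1$ is universal and does not depend on $t_1$.
\end{lemma}

\begin{proof}
Put $a=\frac12\iota\sqrt{t_0}$. On $B=B(x_0,t_0,a)$ define $b=-8\log\psi$, where $\psi=1-d(x_0,\cdot)^2/a^2$. The function $b$ is smooth, nonnegative and proper. Since $|\nabla\psi|^2=4(1-\psi)/a^2$ and $\Delta\psi\ge-C/a^2$,
\begin{equation}\label{top}
R+\Delta b-\tfrac14|\nabla b|^2=R-8\frac{\Delta\psi}{\psi}-8\frac{|\nabla\psi|^2}{\psi^2}\le\frac C{t_0}.
\end{equation}
For a time-preserving curve $\gamma:[t,t_0]\to\M$ with $\gamma(t_0)\in B$, put
\[
\A(\gamma)=b(\gamma(t_0))+\int_t^{t_0}(R+|\dot\gamma|^2)\,ds+4\phi(\gamma(t)).
\]
Let $m(t)$ be the infimum of $\A$, with both endpoints free. By (S2), $|\frac d{ds}\log R|\le C(R+|\dot\gamma|^2)$ wherever $R$ is large. So curves of bounded action stay in a compact subset of $\M$, and a minimizer exists whenever $m(t)<\infty$.

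Let $\gamma$ be a minimizer and put $X=\dot\gamma$. The first variation gives
\[
\nabla_XX=\tfrac12\nabla R+2\Ric(X),\qquad X(t_0)=-\tfrac12\nabla b,\qquad X(t)=2\nabla\phi.
\]
It follows that $\frac d{ds}(R-|X|^2)=\D_sR-2\Ric(X,X)$ along $\gamma$.

Choose orthonormal fields $Y_1,Y_2,Y_3$ along $\gamma$ with $\nabla_XY_i=\Ric(Y_i)$. Vary $\gamma(s)$ along the $g(s)$-geodesic in the direction $Y=Y_i$. The second variation of the integral in $\A$ is
\[
\int_t^{t_0}\Big(\nabla^2R(Y,Y)+2|\Ric(Y)|^2-2\langle\Rm(X,Y)Y,X\rangle-2\langle\dot\Gamma(Y,Y),X\rangle\Big)ds,
\]
where $\dot\Gamma$ is the time derivative of the Levi-Civita connection. By the contracted Bianchi identity, $\sum_i\dot\Gamma(Y_i,Y_i)=0$. The sum over $i$ is therefore
\[
\int_t^{t_0}\big(\D_sR-2\Ric(X,X)\big)\,ds=\big[R-|X|^2\big]_t^{t_0}.
\]
Adding the boundary terms, and using minimality, we obtain
\[
(R-4\Delta\phi-4|\nabla\phi|^2)(\gamma(t))\le(R+\Delta b-\tfrac14|\nabla b|^2)(\gamma(t_0)).
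\]
By \eqref{top}, $R-4\Delta\phi\le C/t_0$ at $\gamma(t)$.

Extending $\gamma$ backward along a worldline changes its action at the rate $R-4\Delta\phi$. So $m(s)\le m(t)+C(t-s)/t_0$ for $s$ slightly less than $t$. The same extension, with the compactness noted above, shows that $m(s)\le\liminf_{s'\downarrow s}m(s')$. By a continuity argument starting at $t_0$, the function $m$ is finite and $m(0)\le m(t)+Ct/t_0$ for all $t$.

Finally, let $\gamma$ be a minimizer for $m(0)$. Since $\frac d{ds}\phi(\gamma)=\Delta\phi+\langle\nabla\phi,\dot\gamma\rangle$,
\[
\int_0^t\big(R-4\Delta\phi-4\langle\nabla\phi,\dot\gamma\rangle+|\dot\gamma|^2\big)ds=\A(\gamma)-\A(\gamma|_{[t,t_0]})\le m(0)-m(t).
\]
The integrand is at least $Q+\frac12|\dot\gamma|^2-17$, and \eqref{action} follows.
\end{proof}

\begin{proposition}\label{center}
There is a point $p\in M$ with the following property. For each $A\ge2$ there are $t_A>0$ and $C_A<\infty$, depending only on $A$, such that for $t\le t_A$ the worldline of $p$ exists at time $t$, $\inj(p,t)\ge A\sqrt t$, and $P(p,t,A\sqrt t,-(1-A^{-1})t)$ is unscathed with $q\le C_A$.
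\end{proposition}

\begin{proof}
By \eqref{action}, the length of $\gamma|_{[0,t]}$ is at most $\sqrt{C_1}\,t/\sqrt{t_0}$. Put $D=2(1+\sqrt{C_1})$. Choose a universal $\theta\in(0,1)$ with
\[
\theta\le c(\iota,D)^2,\qquad 4C_1\theta\le\eps(\tfrac12,10),\qquad C_1\theta\le10^{-6}.
\]
Now fix $t_1$ so small that Lemma \ref{flat} applies at $(x_0,t_0)$ with the parameter $A=D+4/\theta$. From here on, $t_0$ lies between universal positive constants. By parts (1) and (2) of that lemma, $\gamma(t)$ is $\frac12\sqrt t$-regular for $t\in[\frac12\theta t_0,\theta t_0]$.

Suppose that $\gamma(t)$ is $\frac12\sqrt t$-regular for all $t\in[s,\theta t_0]$, where $s\le\frac12\theta t_0$. By \eqref{action}, there is an $s'\in[\frac32s,2s]$ with $Q(\gamma(s'))\le4C_1/t_0$. Lemma \ref{flat} applies at $\gamma(s')$ with parameters $\frac12$ and $10$. The curve $\gamma|_{[0,s']}$ has length at most $10^{-3}\sqrt{s'}$. So for $t\in[\frac12s,s]$, the injectivity radius at $\gamma(t)$ is at least $0.45\sqrt{s'}\ge\frac12\sqrt t$. Hence $\gamma(t)$ is $\frac12\sqrt t$-regular, and $q\le C$ on the $\sqrt t$-ball around it. By induction, both conclusions hold for all $t\in(0,\frac12\theta t_0]$.

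Put $p=\gamma(0)$, and let $d(t)$ be the time-$t$ distance from the worldline of $p$ to $\gamma(t)$. As long as $d\le\sqrt t$, we have $d'\le|\dot\gamma|+Ct^{-1/2}d$, because $|\Ric|\le(Cq/t)^{1/2}$. So for small $t$ the worldline exists and $d(t)\le Ct$. The proposition follows by applying Lemma \ref{flat} at $\gamma(9A^2t)$, with parameters $\frac12$ and $9A^3$.
\end{proof}

\section{The ball of radius $r$ at time $\Lambda r^6$}\label{sec-ball}

Rescaling $g_M$ and $\sigma$ together adds a constant to $\phi$ and leaves $g$ unchanged. So we can assume that $\sigma(p)=1$, i.e. $\phi(p,0)=0$. By Proposition \ref{center}, $|\phi(p,t)|\le C\sqrt t$ for small $t$.

Let $L$ and $\Lambda$ be large parameters, to be fixed in that order. Let $r$ be small in terms of both, and put
\[
T=r^2,\qquad t_*=\Lambda r^6.
\]
Apply Proposition \ref{center} at time $T$, with $A=10(3+L)$. We obtain normal coordinates $x$ at $p$ for the metric $\hat g(T)$, defined on $\{|x|\le(3+L)r\}$. We transport them along worldlines and write
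\[
\hat g(s)=\delta+h_s,
\]
where $\delta$ is the Euclidean metric. The curvature of $\hat g(T)$ is $O(r^{-1})$, its covariant derivative is $O(r^{-2})$, and its scalar curvature is $O(1)$. In particular,
\begin{equation}\label{hT}
|h_T|\le Cr,\qquad|\D h_T|\le C.
\end{equation}
For a function or tensor $f$ on $\{|x|<2r\}$, put
\[
\|f\|^2=\frac1r\int_{|x|<2r}\frac{|f|^2}{|x|^2}\,dx.
\]

\subsection{Backward regularity}

\begin{lemma}\label{reg}
There are universal choices of $L$ and $\Lambda$ for which the following holds when $r\le c$. The worldlines through $\{|x|\le3r\}$ exist on $[t_*,T]$. For $s\in[t_*,T]$ we have $|h_s|\le\frac1{10}$, $|\D g|\le s^{-1/2}$ and $|\phi|\le Cr$ on this set, and $\|q(\cdot,s)^{1/2}\|\le C$.
\end{lemma}

\begin{proof}
Put $\beta(s)=r^{1/2}s^{1/4}$, so that $\sqrt s\le\beta(s)\le r$ for $s\le T$. Let $\eta>0$ be a small absolute constant. Consider the following statement about a time $s$.

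$(H_s)$ \emph{The worldlines through $\{|x|\le3r+L\beta(s)\}$ extend back to time $s$, and at that time they satisfy}
\[
s|\Rm|+s^{3/2}|\nabla\Rm|\le\eta\,(t_*/s)^{1/4}.
\]

For $s\in[T/3,T]$ we have $q\le C$, so $(H_s)$ holds if $\Lambda$ is large. Suppose that $(H_s)$ holds for all $s\in[s_1,T]$, where $t_*\le s_1\le T/3$. Integrating the Ricci flow equation backward from $T$ gives, on this region,
\begin{equation}\label{boot}
|g-\delta|\le\tfrac1{20},\qquad|\D g|\le s^{-1/2},\qquad\int_{s_1}^T\sup|R|\,ds\le1,
\end{equation}
provided that $\eta$ and $r$ are small. The constants below do not depend on $\Lambda$.

We first bound the integral of $Q$. Choose a smooth nondecreasing function $\chi$ that vanishes on $(-\infty,0]$, equals one on $[1,\infty)$ and satisfies $\chi''\ge-C\chi$. Put
\[
\psi=\chi(\xi),\qquad\xi=L+\frac{3r-|x|}{\beta(s)}.
\]
Where $\chi'\neq0$, \eqref{boot} gives $|\Delta|x||\le C_2s^{-1/2}$ for an absolute constant $C_2$. Hence
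\[
\D_s\psi=\frac{L-\xi}{4s}\chi',\qquad\Delta\psi\ge-\frac{C}{r\sqrt s}\chi-\frac{C_2}{s}\chi'.
\]
Fix $L\ge\max(30,4C_2+1)$. Then $\D_s\psi+\Delta\psi\ge-C\psi/(r\sqrt s)$. Since $\Box Q\ge0$ and $Q>0$,
\[
\frac d{ds}\int Q\psi\,dV\ge-\Big(\frac C{r\sqrt s}+\sup|R|\Big)\int Q\psi\,dV.
\]
The coefficient has bounded integral over $[s_1,T]$, and $Q\le C$ at time $T$. Therefore
\begin{equation}\label{mass}
\int_{|x|\le3r+(L-1)\beta(s)}Q(x,s)\,dx\le Cr^3\qquad\text{for }s\in[s_1,T].
\end{equation}

Now let $\max(t_*,\frac23s_1)\le s\le s_1$ and $|x|\le3r+L\beta(s)$. Since $L\ge30$, the ball $\{|y-x|<\sqrt s\}$ lies in the domain of \eqref{mass} at time $2s$. Also, the concentric ball of radius $3\sqrt s$ lies in the region of $(H_{s'})$ for all $s'\in[\frac32s,2s]$. Choose $y$ in the smaller ball at which $Q(y,2s)$ is at most its average over that ball. By \eqref{boot} and \cite{CGT}, $(y,2s)$ is $\iota'\sqrt{2s}$-regular for an absolute constant $\iota'$. By \eqref{mass},
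\[
2sQ(y,2s)\le Cr^3s^{-1/2}\le C\Lambda^{-1/2}.
\]
If $\Lambda$ is large, Lemma \ref{flat} applies at $(y,2s)$ with $A=10$. It shows that $(x,s)$ exists and
\begin{equation}\label{qavg}
q(x,s)\le Cs^{-3/2}\int_{|y-x|<\sqrt s}Q(y,2s)\,dy\le Cr^3s^{-3/2}.
\end{equation}
Thus $s|\Rm|+s^{3/2}|\nabla\Rm|\le C\Lambda^{-1/4}(t_*/s)^{1/4}$ at $(x,s)$. For large $\Lambda$ this gives $(H_s)$. By induction, $(H_s)$ holds on $[t_*,T]$. The bounds on $h_s$, $\D g$ and $\phi$ follow from \eqref{boot} and $|\nabla\phi|\le1$.

Integrating the first inequality in \eqref{qavg}, and using \eqref{mass}, gives
\begin{equation}\label{morrey}
\int_{|x|<3r}q(x,s)\,dx\le Cr^3\qquad\text{for }s\in[t_*,T].
\end{equation}
We claim that $\int_{|x|<2r'}q(x,s)\,dx\le Cr'^3$ for every $r'\le r$. If $r'^2\le s$, this follows from Proposition \ref{center}. If $r'^2>s$, apply \eqref{morrey} with $r'$ in place of $r$. This is allowed since $\Lambda r'^6\le s$, and both coordinate systems are $1.1$-biLipschitz charts for $\hat g(s)$ centered at $p$. Summing the claim over dyadic annuli gives $\|q^{1/2}\|\le C$.
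\end{proof}

\subsection{The volume estimate}
Write $\omega=x/|x|$. For a symmetric $2$-tensor $k$ put
\begin{equation}\label{Ldef}
\Lin_r(k)=\frac12\int_{|x|<r}\Big(\tr k-\frac{r^2}{|x|^2}k(\omega,\omega)\Big)dx,
\end{equation}
where the trace is Euclidean. This is the first variation, in the direction $k$, of the volume of the Euclidean $r$-ball.

We have $\D_s\hat g=-2e^{2\phi}(\Ric-\Delta\phi\,g)$. By \eqref{q} and Lemma \ref{reg}, for $s\in[t_*,T]$,
\begin{equation}\label{norms1}
\|\Ric\|+\|\Delta\phi\|+\|\D_s\hat g\|\le Cs^{-1/2},\qquad\|\D\D_s\hat g\|\le Cs^{-1}.
\end{equation}
Integrating from $T$ and using \eqref{hT}, we get
\begin{equation}\label{norms2}
\|h_s\|+\|g(s)-\delta\|\le Cr,\qquad\|\D g(s)\|\le C\big(1+\log(T/s)\big).
\end{equation}

\begin{lemma}\label{linear}
We have $|\Lin_r(h_{t_*})|\le Cr^5$.
\end{lemma}

\begin{proof}
First consider the time $T$. In normal coordinates $h_T(\omega,\omega)=0$, so by \eqref{hT},
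\[
\Lin_r(h_T)=\vol_{\hat g(T)}\{|x|<r\}-c_3r^3+O(r^5).
\]
Let $a(u)$ be the area of the geodesic sphere of radius $u\le r$ in $\hat g(T)$. Its second fundamental form $\mathrm{II}$ is $u^{-1}\mathrm{Id}+O(u/r)$; let $H$ be its trace. The Riccati equation, the Gauss equation and the Gauss--Bonnet theorem give
\[
a''=4\pi+\frac12\int\big(H^2-|\mathrm{II}|^2-R_{\hat g}\big).
\]
Here $\frac12(H^2-|\mathrm{II}|^2)=H/u-1/u^2+O(1)$ and $R_{\hat g}=O(1)$. Thus $f=a-4\pi u^2$ satisfies
\[
\big(u(f/u)'\big)'=f''-f'/u+f/u^2=O(u^2).
\]
Since $f$ vanishes to fourth order at zero, it follows that $|f|\le Cu^4$. Hence $\Lin_r(h_T)=O(r^5)$.

Next we estimate the time derivative. Put $X=r^2x/|x|^2-x$. This vector field vanishes on $\{|x|=r\}$, and for any symmetric $k$,
\begin{equation}\label{algebra}
\tr k-\frac{r^2}{|x|^2}k(\omega,\omega)=\frac12\langle k,\D X\rangle+\Big(\frac32-\frac{r^2}{2|x|^2}\Big)\tr k.
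\end{equation}
The Bianchi identity for $g(s)$ gives $\int_{|x|<r}\langle\Ric-\frac12Rg,\nabla X\rangle\,dV=0$. The singularity at the origin contributes nothing, as $|X|\le r^2/|x|$. Replace the metric and connection in this identity by the Euclidean ones. Since $|\D X|\le Cr^2/|x|^2$, the Cauchy--Schwarz inequality bounds the error by
\[
Cr^3\|\Ric\|\big(\|g-\delta\|+r\|\D g\|\big)\le C\mathcal E(s),\qquad\mathcal E(s)=r^4s^{-1/2}\big(1+\log(T/s)\big).
\]
The same bound applies to the errors made by replacing $e^{2\phi}$ by $1$, $\Delta\phi\,g$ by $\Delta\phi\,\delta$, and $\tr\Ric$ by $R$. The Euclidean divergence of $X$ is $r^2/|x|^2-3$. So \eqref{algebra} yields
\[
\frac d{ds}\Lin_r(h_s)=-\frac14\int_{|x|<r}(R-4\Delta\phi)\Big(3-\frac{r^2}{|x|^2}\Big)dx+O(\mathcal E(s)).
\]
By Lemma \ref{Q}, $|R-4\Delta\phi|\le8q$, so the integral is $O(r^3)$. Integrating over $s\in[t_*,r^2]$ proves the lemma.
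\end{proof}

Let $\ell(x)$ be the $\hat g(t_*)$-length of the straight segment from $0$ to $x$.

\begin{lemma}\label{star}
There is a star-shaped set $U\subset\{|x|<2r\}$ on which $\ell\le r$, with
$\vol_{\hat g(t_*)}U\ge c_3r^3-Cr^5$.
\end{lemma}

\begin{proof}
Write $h=h_{t_*}$. For $\omega\in S^2$ put
\[
Y(\omega)=\frac12\int_0^rh_{u\omega}(\omega,\omega)\,du,\qquad Z(\omega)=\sup_{r/2\le u\le2r}|h_{u\omega}|,
\]
where $h_{u\omega}$ is the value of $h$ at the point $u\omega$. By \eqref{norms2}, $\int_{S^2}Y^2\le Cr^4$.

The one-dimensional Sobolev inequality on rays, with \eqref{norms1}, gives
\[
\int_{S^2}\sup_{r/2\le u\le2r}|\D_s\hat g|^2\le C\big(\|\D_s\hat g\|^2+r\|\D_s\hat g\|\,\|\D\D_s\hat g\|\big)\le Crs^{-3/2}.
\]
Take square roots and integrate in $s$. Using \eqref{hT}, we obtain $\int_{S^2}Z^2\le Cr^2$.

Put $r_\omega=r-Y-2|Y|Z$ and $U=\{u\omega:0\le u<r_\omega\}$. Since $|h|\le\frac1{10}$, we have $|r_\omega-r|\le2|Y|\le r/10$. The inequality $\sqrt{1+z}\le1+z/2$ gives
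\[
\ell(r_\omega\omega)\le r_\omega+Y+\tfrac12|r_\omega-r|Z\le r.
\]
The volume density of $\hat g(t_*)$ is $1+\frac12\tr h+O(|h|^2)$. Integration in polar coordinates gives
\[
\vol U\ge c_3r^3+\frac12\int_{|x|<r}\tr h\,dx-r^2\int_{S^2}Y-C\Big(r^3\|h\|^2+r^2\int_{S^2}|Y|Z+r\int_{S^2}Y^2\Big).
\]
The two linear terms add up to $\Lin_r(h)$, and the last bracket is $O(r^5)$. Now apply Lemma \ref{linear}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec-proof}

It remains to prove Proposition \ref{reduced}. We keep the normalization $\sigma(p)=1$. It suffices to treat $r\le c$, since the asserted inequality is vacuous for larger $r$ once $C\ge c^{-2}$.

Let $F$ be the heat flow on $\M$ of $F_0=d_{g_M}(p,\cdot)$. At time zero, $|\nabla F|\le e^\phi$ and $e^\phi=\sigma\le1+F$. The function $e^{\phi+t}$ is a supersolution because $|\nabla\phi|\le1$, while $e^\phi$ and $|\nabla F|$ are subsolutions. By Lemma \ref{maxp},
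\begin{equation}\label{F}
|\nabla F|\le e^{\phi+t},\qquad e^\phi\le1+F.
\end{equation}
By \eqref{local} and Proposition \ref{center}, $|\D_tF|=|\Delta F|\le Ct^{-1/2}$ along the worldline of $p$. Put $a=\sqrt{t_*}=\sqrt\Lambda\,r^3$. Then $F(p,t_*)\le Ca$. By \eqref{F}, $F(\cdot,t_*)$ is $e^{t_*}$-Lipschitz for $\hat g(t_*)$. Therefore
\begin{equation}\label{FU}
F(\cdot,t_*)\le\ell+Ca\qquad\text{on }U.
\end{equation}

On $\M_{[0,t_*]}$ define
\[
\Psi=1-\exp\Big(\frac{F-r}{a}+\frac{8t}{a^2}\Big),\qquad v=e^\phi\max(\Psi,0).
\]
Where $\Psi>0$ we have $F<r$, so $|\nabla F|\le2$ by \eqref{F}. At such points
\[
\Box(e^\phi\Psi)=e^\phi\big(\Box\Psi-2\langle\nabla\phi,\nabla\Psi\rangle-\Psi|\nabla\phi|^2\big)\le e^\phi(1-\Psi)\Big(-\frac4{a^2}+\frac4a\Big)\le0.
\]
Thus $v$ is a bounded subsolution. At time zero, $\max(\Psi,0)$ is at most one and vanishes outside the $g_M$-ball $B(p,r)$. Since $e^{3\phi}dV$ is the volume form of $\hat g$, Lemma \ref{L1} gives
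\[
\vol_{g_M}B(p,r)\ge e^{-13t_*}\int_U\Psi\,dV_{\hat g(t_*)}.
\]
By \eqref{FU}, $\Psi\ge1-Ce^{(\ell-r)/a}$ on $U$. Along each ray of $U$, the function $\ell$ increases at a rate at least $\frac12$ and stays below $r$. So the integral of $e^{(\ell-r)/a}$ over $U$ is at most $Cr^2a\le Cr^5$. By Lemma \ref{star},
\[
\vol_{g_M}B(p,r)\ge e^{-13\Lambda r^6}(c_3r^3-Cr^5)\ge c_3r^3(1-Cr^2).
\]
This proves Proposition \ref{reduced}, and with it Theorem \ref{main} and Corollary \ref{cor}. \qed

\section{Optimality of the error term}

In this section we prove Theorem \ref{sharp}. The idea is to perturb a metric by a conformal plane wave. Very small balls detect the second derivative of the wave, while balls spanning many periods detect a nonlocal quantity. We arrange that, at each point, one of the two produces a deficit.

For a smooth $2\pi$-periodic function $f$, put
\[
\mathcal D(y,\tau)=\int_{|x|<1}f(y+\tau x_1)\,(3-|x|^{-2})\,dx,\qquad x\in\R^3.
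\]

\begin{lemma}\label{wave}
There is an $f$ such that for each $y$ there is a $\tau>0$ with $\mathcal D(y,\tau)<0$.
\end{lemma}

\begin{proof}
Put $f(y)=\sum_{n\ge1}ne^{-n\eps}\cos ny$, with $\eps>0$ small. As $\tau\to0$,
\[
\mathcal D(y,\tau)=\frac{8\pi}{45}f''(y)\tau^2+O(\tau^4).
\]
On the other hand, integrating first over the planes $x_1=z$ gives
\[
\int_{|x|<1}\cos(\xi x_1)(3-|x|^{-2})\,dx=\pi\int_{-1}^1\big(3(1-z^2)+2\log|z|\big)\cos(\xi z)\,dz,
\]
which equals $-2\pi^2/\xi+O(\xi^{-2})$ as $\xi\to\infty$. Hence
\[
\lim_{\tau\to\infty}\tau\mathcal D(y,\tau)=-2\pi^2\sum_{n\ge1}e^{-n\eps}\cos ny=-2\pi^2\,\frac{e^{-\eps}(\cos y-e^{-\eps})}{|1-e^{iy-\eps}|^2}.
\]
If $\cos y>e^{-\eps}$, a large $\tau$ works. Otherwise, taking $y\in[-\pi,\pi]$, we have $|y|\ge\sqrt\eps$. With $\zeta=y+i\eps$,
\[
-f''(y)=\operatorname{Re}\sum_{n\ge1}n^3e^{in\zeta}=\operatorname{Re}\frac{2+\cos\zeta}{8\sin^4(\zeta/2)}=\frac{2+\cos y}{8\sin^4(y/2)}\big(1+O(\sqrt\eps)\big)>0.
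\]
So a small $\tau$ works.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $(M,g_0)$ be a closed orientable hyperbolic $3$-manifold that fibers over the circle, with submersion $\vartheta:M\to\R/2\pi\mathbb Z$. It is not a graph manifold, since its simplicial volume is positive. Let $f$ be as in Lemma \ref{wave}. By compactness, there are $c_0>0$ and a finite set $\mathcal T\subset(0,\infty)$ such that $\min_{\tau\in\mathcal T}\mathcal D(y,\tau)\le-c_0$ for all $y$.

For a large constant $B$ and an integer $\lambda\to\infty$, put
\[
g_\lambda=\exp\big(2B\lambda^{-2}f(\lambda\vartheta)\big)\,g_0.
\]
The scalar curvature of $g_\lambda$ is bounded independently of $\lambda$. So $\rho_p$ has a positive lower bound independent of $p$ and $\lambda$.

Given $p$, put $y=\lambda\vartheta(p)$ and $k=\nabla\vartheta(p)$. In $g_0$-normal coordinates at $p$, dilated by $\lambda$, we have
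\[
\lambda^2g_\lambda=\delta+\lambda^{-2}\big(2Bf(y+k\cdot x)\,\delta+h^0\big)+O(\lambda^{-3}),
\]
smoothly on compact sets and uniformly in $p$. Here $h^0$ is the quadratic term of $g_0$, which does not depend on $B$. By the first variation formula \eqref{Ldef}, the ball of radius $s$ in this metric has volume
\[
c_3s^3+\lambda^{-2}\big(Bs^3\mathcal D(y,s|k|)+\Lin_s(h^0)\big)+O(\lambda^{-3}).
\]
Choose $\tau\in\mathcal T$ with $\mathcal D(y,\tau)\le-c_0$, and put $s=\tau/|k|$. These values of $s$ lie in a fixed compact subset of $(0,\infty)$. Fix $B$ so large that the bracket is always at most $-2c_3s^5$. For large $\lambda$, the radius $r=s/\lambda$ then satisfies
\[
\vol_{g_\lambda}B(p,r)\le c_3r^3(1-r^2).
\]
Since $\rho_p$ is bounded below and $r\to0$ uniformly in $p$, the theorem follows.
\end{proof}

\end{document}
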